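# GOE Law for the Ratio of Consecutive Level Spacings in One plus Two-Body Embedded Ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one plus two-body embedded Gaussian orthogonal ensembles have GOE level fluctuations when the particle number is fixed and the number of orbitals tends to infinity. The result covers fermions and bosons, with and without spin, in every total-spin sector and at all positive interaction strengths. It holds for a single member of the ensemble: the empirical distribution of the ratio of consecutive spacings converges in probability to that of the infinite GOE.

## I. INTRODUCTION

The embedded ensembles EGOE(1+2) for fermions and BEGOE(1+2) for bosons are standard random matrix models of nuclei, atoms, quantum dots and trapped gases [1,2]. A GOE is placed in the two-particle space, carried to the $m$-particle space and added to a mean field. With $N$ orbitals, a matrix of dimension of order $N^m$ is thus built from about $N^4$ random numbers. Its level fluctuations have nevertheless long been believed to be those of the GOE.

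Early tests depended on how the spectrum was unfolded [2]. Chavda and Kota [3] avoided this by using the ratio of consecutive spacings [4,5]. For five ensembles, at dimensions below 2000, they found close numerical agreement with the GOE.

The analytical situation has remained unsettled. Benet, Rupp and Weidenmüller [6] argued that $k$-body ensembles have Wigner–Dyson statistics for $2k>m$, but not for $2k\lesssim m$, as $N\to\infty$. Refs. [7] disputed the second conclusion, also without proof. A recent review still records the absence of a proof [8]. Among nearby rigorous results, Benigni and Cipolloni [9] obtained a local law for the Sachdev–Ye–Kitaev model at scales far above the level spacing. Guionnet, Huang and Wang [10] proved bulk universality for polynomials in Wigner matrices, where the number of random variables is of the order of the squared dimension.

The purpose of this paper is to prove the GOE law for all five ensembles of Ref. [3], for every fixed $m\ge3$. We use the polynomial method [11], the stability analysis of matrix Dyson equations [12], resolvents along characteristics [13], and comparison with a small GOE perturbation [14,15]. The main new step is an induction on the energy resolution in which errors do not accumulate.

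Section II collects the GOE results that are needed. Section III describes the ensembles and states the theorem. Section IV gives estimates at coarse resolution, and Section V carries them down to near the level spacing. Section VI derives the spacing law, and Section VII gives conclusions.

## II. RATIO OF CONSECUTIVE SPACINGS FOR THE GOE

For levels $E_1\le\dots\le E_D$, put
$$r_i=\frac{E_{i+2}-E_{i+1}}{E_{i+1}-E_i},\qquad \tilde r_i=\min(r_i,1/r_i).$$
The bulk limit of the GOE is the stationary ergodic point process $\mathrm{Sine}_1$, taken here with unit density. Let $s_1,s_2,\dots$ be its successive spacings seen from a typical level, and let $P_{\rm GOE}(r)$ be the law of $s_2/s_1$. The surmise of Ref. [5] approximates this law, and the numerical value given there is $\langle\tilde r\rangle_{\rm GOE}\simeq0.5307$.

We use the following result of Landon, Sosoe and Yau [15, Theorem 2.2]. Let $H_0$ be a bounded real symmetric $D\times D$ matrix, and $\mathsf W$ a GOE with off-diagonal variance $1/D$. Suppose that
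$$c\le D^{-1}\,\mathrm{Im\,Tr}(H_0-z)^{-1}\le C$$
for $|\mathrm{Re}\,z-E|\le\ell$ and $\eta_*\le\mathrm{Im}\,z\le10$. Suppose also, for some $\delta>0$, that $\eta_*\ge D^{\delta-1}$, $\ell\le D^{-\delta}$ and $D^\delta\eta_*\le t\le D^{-\delta}\ell^2$. Then the correlation functions of $H_0+\sqrt t\,\mathsf W$ at $E$, rescaled by the free-convolution density, converge to those of $\mathrm{Sine}_1$.

## III. EMBEDDED ENSEMBLES WITH AND WITHOUT SPIN

Take $m$ particles of spin $\mathbf s\in\{0,\frac12,1\}$. Let $\mathcal U\ne0$ be the space of highest-weight vectors of total spin $S$ in $(\mathbb R^{2\mathbf s+1})^{\otimes m}$. Let $p^\alpha_{ik}$ project onto spin $\alpha=0,\dots,2\mathbf s$ of the pair $(i,k)$. On $\mathcal K=(\mathbb R^N)^{\otimes m}\otimes\mathcal U$ define
$$H=\sum_ih_i+X,\qquad X=\frac1{2N}\sum_{i\ne k}\sum_\alpha\lambda_\alpha U^\alpha_{ik}\,p^\alpha_{ik}.\tag{1}$$
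Here $h=\mathrm{diag}(\varepsilon_x/N)$, and the $U^\alpha$ are independent GOEs on $\mathbb R^N\otimes\mathbb R^N$ with unit off-diagonal variance. Subscripts indicate the orbital factors, or *legs*, on which a matrix acts.

Let $\mathsf P$ project onto the antisymmetric or symmetric subspace $\mathcal H$, of dimension $D\asymp N^m$. On $\mathcal H$, the matrix $NH$ is the usual $h(1)+\sum_\alpha\lambda_\alpha\{V^\alpha(2)\}$. The five ensembles of Ref. [3] are:

1. EGOE(1+2): fermions with $\mathbf s=0$.
2. EGOE(1+2)-$\mathbf s$: fermions with $\mathbf s=\frac12$.
3. BEGOE(1+2): bosons with $\mathbf s=0$.
4. BEGOE(1+2)-$F$: bosons with $\mathbf s=\frac12$.
5. BEGOE(1+2)-$S1$: bosons with $\mathbf s=1$.

We assume $\varepsilon_x=x+O(N^{1/2})$, which includes the choice $x+1/x$ made there.

**Theorem.** *Fix $m\ge3$, the statistics, $\mathbf s$, $S$ and strengths $\lambda_\alpha>0$, and let $N\to\infty$. The eigenvalue distribution of $H$ on $\mathcal H$ converges to one with a continuous density $\rho$. Put $\hat s_i=D\rho(E_i)(E_{i+1}-E_i)$. For every $k$ and every bounded continuous $f$,*
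$$\frac1D\sum_if(E_i,\hat s_i,\dots,\hat s_{i+k-1})\longrightarrow\int\rho(E)\,\mathbb Ef(E,s_1,\dots,s_k)\,dE$$
*in probability. In particular, the empirical distribution of the $r_i$ converges in probability to $P_{\rm GOE}$, and the mean of the $\tilde r_i$ converges to $\langle\tilde r\rangle_{\rm GOE}$.*

The only fact about spin that we need is that the $p^\alpha_{1k}$ generate all matrices on $\mathcal U$. They generate the transpositions, and hence every $p^\alpha_{ik}$. The claim then follows from Schur–Weyl duality for $\mathbf s=\frac12$ and from Brauer's theorem for $\mathbf s=1$.

**Notation.** Write $X=\sum_ag_aA_a$ with independent standard Gaussians $g_a$, and put $\mathcal S(W)=\sum_aA_aWA_a$. For $z=E+i\eta$, put $G=(H-z)^{-1}$ and $w=\mathrm{Im}\,G$. The normalized trace is $\tau$, and $\mathrm{tr}_i$ is the normalized trace over leg $i$. Besides the operator norm we use $\|W\|_F^2=\mathrm{Tr}\,W^*W$ and $\|W\|_2^2=\tau(W^*W)$.

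Random inequalities are asserted outside events of probability smaller than every power of $1/N$. We write $Y\prec a$, or $Y=O_\prec(a)$, for $\|Y\|\le N^{o(1)}a$, and use $\prec$ likewise for the operator order. All quantities have polynomial bounds and Lipschitz constants. Exceptional events can therefore be ignored in expectations, and estimates become uniform in parameters by a net argument.

We use three standard Gaussian facts [16]:

- The matrix Khintchine inequality: $\sum g_aB_a\prec\|\sum B_aB_a^*\|^{1/2}+\|\sum B_a^*B_a\|^{1/2}$.
- The Maurey–Pisier inequality: for $F$ with values in a normed space, $\|F-\mathbb EF\|_{L^p}\le\frac\pi2\|\partial_{g'}F(g)\|_{L^p}$, where $g'$ is an independent copy of $g$.
- All $L^p$ norms of a vector-valued Gaussian polynomial of fixed degree are comparable.

## IV. ESTIMATES AT COARSE RESOLUTION

In this section operators act on $\mathcal K$, with $|z|\le C$ and $\eta\ge N^{-\delta_0}$ for a small $\delta_0$. The sign $\approx$ means equality up to $N^{-c}$ in norm, with $c$ independent of $\delta_0$. Such errors are negligible against the powers of $\eta$ that occur. We may therefore take $\varepsilon_x=x$.

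### A. Networks

A *cup* inserts two legs in the state $N^{-1/2}\sum_x|xx\rangle$, and a *cap* is its adjoint. Let $\Pi_{ik}$ project legs $i,k$ onto this state. Then $\|\Pi_{ik}\Pi_{il}\|=1/N$ for $k\ne l$.

A *network* is a product of boundedly many cups, caps, leg permutations, spin matrices, factors $U^\alpha/N$, resolvents, and factors $e^{ith}$ with $|t|\le N^{3\delta_0}$. Its *skeleton* keeps only the cups, caps and permutations.

**Lemma 1.** *If the skeleton of a network $Y$ has norm at most $1/N$, then $Y\prec N^{-1/4}$, provided $\delta_0$ is small in terms of the number of factors.*

*Proof.* Replace each resolvent and exponential by a polynomial of degree $N^{4\delta_0}$, accurate to $N^{-10}$ on a large fixed interval. Keeping these polynomials fixed, evaluate the network with $N'$ orbitals and put $\phi(1/N')=\mathbb E\,\tau(Y^*Y)^p$.

In the trace of the skeleton, the legs close into loops, each worth $N'$. A Wick contraction costs $N'^{-2}$ and reconnects strands twice, so it creates at most two loops. A loop carrying powers of $h$ gives $N'$ times a polynomial in $1/N'$. Hence $\phi$ is a polynomial of degree at most $l=CpN^{4\delta_0}$, and it vanishes at $0$ to order at least $2p$.

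For $N'\ge4l^2$, the Gaussian tails of $\|U^\alpha\|/N'$ give $|\phi(1/N')|\le N^{Cp\delta_0}$. On $[0,1/4l^2]$, Markov's inequality reads $\|\phi'\|_\infty\le8l^4\|\phi\|_\infty$. As in Ref. [11], it first extends the bound to this interval and then controls $\phi^{(2p)}$. Taylor's formula gives $\phi(1/N)\le N^{Cp\delta_0}(8l^4/N)^{2p}$, and $p$ is arbitrary. ∎

For ordered pairs of legs $e,e'$ and an independent GOE $U'$,
$$N^{-2}\,\mathbb E\,U'_eWU'_{e'}=N^{-2}\sum_{a,b}|a\rangle\langle b|_e\,W\,\big(|b\rangle\langle a|_{e'}+|a\rangle\langle b|_{e'}\big),\tag{2}$$
where $a,b$ run over pairs of orbitals. Call the two terms *direct* and *transposed*. Each is obtained from $W$ with two cups and two caps.

Setting $W=1$ gives their skeletons. These have norm at most $1/N$, with two exceptions:

- The direct term with $e=e'$ gives $1$.
- The transposed term with disjoint $e=(i,k)$ and $e'=(i',k')$ gives $\Pi_{ii'}\Pi_{kk'}$.

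### B. Trace over one particle

Write $H=H'+h_1+X_*$, where $X_*$ contains the interactions of particle 1. Let $Z^\alpha$ be independent $N\times N$ complex Ginibre matrices with entry variance $1/N$. Put
$$\mathsf Y=2^{-1/2}\sum_{k\ge2}\sum_\alpha\lambda_\alpha Z^\alpha_kp^\alpha_{1k},\qquad\Sigma(W)=\mathbb E\,\mathsf YW\mathsf Y^*.$$
The map $\Sigma$ is bounded, self-adjoint and completely positive. Define
$$K=\mathrm{tr}_1G,\quad H_{\rm eff}=H'-z-\Sigma(K),\quad\Gamma=-\mathrm{Im}\,H_{\rm eff},\quad M_x=(H_{\rm eff}+x)^{-1}.$$
Then $\mathrm{Im}\,M_x=M_x\Gamma M_x^*=M_x^*\Gamma M_x$, and its integral over $\mathbb R$ is $\pi$. Put $J=\int_0^1\mathrm{Im}\,M_x\,dx$.

Write $Y^+=Y$ and $Y^-=Y^*$. For $\beta$ acting trivially on leg 1, let
$$\mathcal T_\pm\beta=\mathrm{tr}_1(G\beta G^\pm),\qquad\mathcal C_\pm\beta=\int_0^1M_x\beta M_x^\pm\,dx.$$

**Lemma 2.** *$K\approx\int_0^1M_x\,dx$. Also $\mathcal T_\pm\approx\mathcal C_\pm(1+\Sigma\mathcal T_\pm)$, as maps in the norm $\|\cdot\|_2$.*

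*Proof.* Let $f=e^{-ith_1}$, and let $Y=G$ or $Y=G\beta G^\pm$. In the second case we regard expressions as maps of $\beta$. Row and column indices then form two sets of legs, $\beta\mapsto1\otimes\beta$ is a cup, and $\mathrm{tr}_1$ is a cap.

Expand $X_*$ to write $\mathrm{tr}_1(fYX_*)=\sum g_au_a$, and put $\mathcal E=\sum(g_au_a-\partial_au_a)$. Both $\sum u_au_a^*$ and $\sum u_a^*u_a$ are sums of networks. Their skeletons come from contracting two factors $\mathrm{tr}_1U/N$, and have norm at most $N^{-2}$. Lemma 1 and the Khintchine inequality give $g'\cdot u(g)\prec N^{-1/8}$.

Put $g_\theta=g\cos\theta+g'\sin\theta$. Its derivative $\dot g_\theta$ is independent of it. Integration by parts in $g'$ gives
$$\mathbb E_{g'}\,\mathcal E(g_\theta)=-\cot\theta\;\mathbb E_{g'}\,\dot g_\theta\cdot u(g_\theta).$$
Since $\mathcal E$ is a sum of networks, $\mathcal E(g_\theta)-\mathcal E(g)\prec\theta\eta^{-C}$. Taking $\theta=N^{-1/16}$ gives $\mathcal E\approx0$.

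Now evaluate $\sum\partial_au_a$ with Eq. (2). A factor $\Pi$ joining particle 1 to another particle is made small by the adjacent cap. Every term with a non-small skeleton therefore contracts particle 1 directly with itself, and these contractions make up $\Sigma$. Thus
$$\mathrm{tr}_1[fG(H_{\rm eff}+h_1)]\approx\mathrm{tr}_1f,$$
$$\mathrm{tr}_1[fG\beta G^\pm(H^\pm_{\rm eff}+h_1)]\approx\mathrm{tr}_1(fG)\,(\beta+\Sigma\mathcal T_\pm\beta).$$
We have $(H_{\rm eff}+h_1)^{-1}=i\int_0^\infty e^{-ith_1}e^{-itH_{\rm eff}}dt$, with $\|e^{-itH_{\rm eff}}\|\le e^{-t\eta}$. Integrating the first relation gives $\mathrm{tr}_1(fG)\approx\int_0^1e^{-itx}M_x\,dx$. Inserting this in the second relation and integrating again finishes the proof. ∎

**Lemma 3.** *$\mathrm{Im}\,K\le C$ and $\|H_{\rm eff}\|\le C$. If $\tau w\ge\rho_0>0$, then $\mathrm{Im}\,K$, $J$ and $\Gamma$ are at least $c(\rho_0)>0$.*

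*Proof.* First, $\mathrm{Im}\,K\approx J\le\pi$. By Lemma 1, $\Sigma(K)\approx\mathcal D(K)$, where
$$\mathcal D(W)=\tfrac12\sum_{k,\alpha}\lambda_\alpha^2\,p^\alpha_{1k}\,\mathrm{tr}_k(W)\,p^\alpha_{1k}.$$
Let $K_2=2^{-1/2}\lambda_\alpha p\,\mathrm{tr}_k(K)p$, acting on the range of $p=p^\alpha_{1k}$. Apply $p\,\mathrm{tr}_k(\cdot)p$ to $\mathrm{Im}\,K\approx\int_0^1M_x^*\Gamma M_x\,dx$. The Kadison–Schwarz inequality gives $\mathrm{Im}\,K_2>K_2^*(\mathrm{Im}\,K_2)K_2$, with the term $\eta$ in $\Gamma$ absorbing the errors.

Hence $\zeta=-K_2-K_2^{-1}$ has positive imaginary part, and $K_2=m_{\rm sc}(\zeta)$, where $m_{\rm sc}$ is the Stieltjes transform of the semicircle. Von Neumann's inequality gives $\|K_2\|\le1$. This bounds $H_{\rm eff}$.

For a density matrix $\varrho$, the function $F(x)=\Gamma^{1/2}M_x\varrho^{1/2}$ lies in the Hardy space of the lower half-plane, with $\int\|F\|_F^2=\pi$. Moreover,
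$$\|F(-iy)\|_F=y^{-1}(\mathrm{Tr}\,\varrho\Gamma)^{1/2}+O(y^{-2}).$$
Since $\log\|F\|_F$ is subharmonic, a positive lower bound on $\mathrm{Tr}\,\varrho\Gamma$ implies one on $\int_0^1\|F\|_F^2=\mathrm{Tr}\,\varrho J$. As $\Gamma\ge\mathcal D(J)$, a lower bound on $\mathrm{Tr}\,\mathcal D(\varrho)J$ implies one on $\mathrm{Tr}\,\varrho J$.

For $W\ge0$ we have $\mathcal D(W)\ge c\,\mathrm{tr}_kW$ for every $k$. Since the $p^\alpha_{1k}$ generate all spin matrices, $\mathcal D^l(W)\ge c\,\tau W$ for some $l$ independent of $N$. Thus $\mathrm{Tr}\,\mathcal D^l(\varrho)J\ge c\rho_0$. Applying the preceding implication $l$ times gives $J\ge c$, and the other bounds follow. ∎

### C. Two resolvents

Let $\mathsf P'$ be the symmetrizer or antisymmetrizer of particles $2,\dots,m$. It commutes with $M_x$, $J$, $\Gamma$ and $\mathsf Y$.

**Lemma 4.** *Suppose $\tau w\ge\rho_0$. Then $\|\mathcal T_+\beta\|_2\le C\|\beta\|_2$. If $\beta=\mathsf P'\beta\mathsf P'$ and $\tau(J\beta)=0$, then*
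$$\eta\,\tau(|G|\beta|G|\beta^*)\prec\eta^{1/6}\|\beta\|_2^2.\tag{3}$$

*Proof.* Define
$$\Psi_0W=\Gamma^{-1/2}\Sigma(J^{1/2}WJ^{1/2})\Gamma^{-1/2},\qquad\Psi_\pm W=J^{-1/2}\mathcal C_\pm(\Gamma^{1/2}W\Gamma^{1/2})J^{-1/2}.$$
Both $\Psi_0$ and $\Psi_-$ are completely positive. We have $\Psi_-1=1$, and $\Psi_01\le1$ because $\Sigma(J)\le\Gamma$.

*Equal half-planes.* For unit vectors $\psi,\chi$ and $\|W\|\le1$, the number $\langle\chi,(\Psi_+W)\psi\rangle$ is the inner product in $L^2[0,1]$ of
$$f_1=\Gamma^{1/2}M_x^*J^{-1/2}\chi,\qquad f_2=W\Gamma^{1/2}M_xJ^{-1/2}\psi.$$
Here $\|f_1\|=1$ and $\|f_2\|\le1$. Both functions are analytic and bounded by $C/(1+|x|)$ in a fixed strip. If $f_1-f_2$ were small on $[0,1]$, the two-constants theorem would make it small in $L^2(\mathbb R)$. This is impossible, because $f_1$ and $f_2$ lie in opposite, hence orthogonal, Hardy spaces.

Thus $\|\Psi_+W\|\le(1-c)\|W\|$, and powers of $\mathcal C_+\Sigma$ decay geometrically in operator norm. The same holds for its trace dual $\Sigma\mathcal C_+$. By interpolation the powers decay in $\|\cdot\|_2$, and Lemma 2 bounds $\mathcal T_+$.

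*A gap.* For $W',W''$ on the range of $\mathsf P'$, we claim
$$\mathbb E\|W'\mathsf Y-\mathsf YW''\|_2^2\ge c\,\mathrm{dist}_2(W',\mathbb C\mathsf P')^2.\tag{4}$$
Otherwise there is a sequence with $\tau W'=0$ and $\|W'\|_2^2+\|W''\|_2^2=1$ along which the left side tends to zero. It then also tends to zero with $\sum_kZ_k$ in place of $\mathsf Y$. That expression equals
$$m-1-2\,\mathrm{Re}\,\Big\langle W',\sum_{k,l}\Pi_{kl}W''\Big\rangle+O(1/N),$$
where $\Pi_{kl}$ joins row leg $k$ to column leg $l$.

Each $\sum_l\Pi_{kl}$ is a projection up to $O(1/N)$. Hence $W'$, $W''$ and $\prod_k(\sum_l\Pi_{kl})W'$ agree up to $o(1)$. Only bijections $k\mapsto l$ survive in the product. So $W'$ is close to a sum of orbital permutations times spin matrices. After symmetrization it is close to $W_0\mathsf P'$, where $W_0$ is a spin matrix commuting with $\mathsf P'$.

The left side of Eq. (4) now equals $c\sum\lambda_\alpha^2\|[W_0,p^\alpha_{1k}]\|_2^2+o(1)$. Thus $W_0$ is nearly scalar, contradicting the normalization.

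*Opposite half-planes.* Work on the range of $\mathsf P'$, and put
$$\varphi(W)=\tau(\Gamma J^{1/2}WJ^{1/2}),\qquad\varphi'(W)=\tau(J\Gamma^{1/2}W\Gamma^{1/2}).$$
Both are comparable to $\tau$ on positive matrices. They satisfy $\varphi\Psi_-=\varphi'$ and $\varphi'\Psi_0\le\varphi$. With $\mathsf K=J^{1/2}\mathsf Y\Gamma^{-1/2}$,
$$\Psi_0(|W|^2)-|\Psi_0W|^2\ge\mathbb E\,|W\mathsf K-\mathsf K\Psi_0W|^2.$$
Combining this with Kadison–Schwarz for $\Psi_-$ and with Eq. (4) gives
$$\varphi(|W|^2)-\varphi(|\Psi_-\Psi_0W|^2)\ge c\,\mathrm{dist}_2(W,\mathbb C\mathsf P')^2.$$

Take $W=J^{-1/2}(\mathcal T_-\beta)J^{-1/2}$ with $\|\beta\|_2=1$. Both $\mathcal T_-$ and its dual send $1$ to $\mathrm{Im}\,K/\eta$, so $\|W\|_2\le C/\eta$. Lemma 2 gives $\|W-\Psi_-\Psi_0W\|_2\le C$. Hence $\mathcal T_-\beta$ is within $C\eta^{-1/2}$ of $\mathbb CJ\mathsf P'$. For $\tau(J\beta)=0$ this yields $\tau(w\beta w\beta^*)\le C\eta^{-1/2}$.

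Write $w_y=\mathrm{Im}\,G(E+iy)$. We will often use
$$|G|\asymp\sum_{y=2^i\eta\le C}w_y,\qquad i=0,1,\dots\tag{5}$$
Here it gives $\mathrm{tr}_1|G|\prec1$. For $a\ge1$,
$$|G|\otimes|G|\le4a^2\,w\otimes w+(a\eta)^{-1}(|G|\otimes1+1\otimes|G|).$$
The choice $a=\eta^{-1/6}$ proves Eq. (3). ∎

For fixed $z$, the expansion in Lemma 1 and Gaussian concentration show that $\tau G(z)$ converges. Lemma 1 also shows that normalized traces of $G$ and $G^2$ on $\mathcal K$ and on $\mathcal H$ agree up to $\approx$. By Lemma 4, $|\tau G^2|\le C(\rho_0)$ wherever $\tau w\ge\rho_0$. Hence $\max(\tau w,\rho_0)$ is uniformly Lipschitz in $z$ for each $\rho_0$, and the limit has a continuous density $\rho$.

From now on, $E$ lies in a compact interval $I$ on which $\rho>0$. There $\tau w\asymp1$, and $\tau w=\pi\rho(E)+o(1)$ when $\eta=o(1)$. Constants, including $\delta_0$, may depend on $I$.

### D. Spreading widths

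For a real interaction, the transposed terms in Eq. (2) have norm of order one. They could cancel the direct terms on special paired states. The next lemma rules this out.

**Lemma 5.** *On $\mathcal H$, $c\le\mathcal S(w)\le C$.*

*Proof.* Let $X'=\sum_eX'_e$ be an independent copy of $X$, summed over unordered pairs. By Lemmas 1 and 3,
$$\mathbb E\,X'_ewX'_e\approx a_e:=\tfrac12\sum_\alpha\lambda_\alpha^2\,p_e^\alpha\,\mathrm{tr}_e(w)\,p_e^\alpha,\qquad c\le a_e\le C.$$
Cauchy–Schwarz bounds every cross term, which proves the upper bound.

Let $\psi\in\mathcal H$ be a unit vector and put $\xi^2=\langle\psi,\mathcal S(w)\psi\rangle$. Cauchy–Schwarz gives $\mathbb E\,X'_ewX'\psi=O(\xi)$. Take $e=\{1,k\}$ and multiply by $a_e^{-1}$. This gives
$$\psi=\sum_{l\ne1,k}B_{kl}\psi+O(\xi)+o(1).\tag{6}$$
The bounded operator $B_{kl}$ is $-a_e^{-1}$ times the transposed terms whose skeleton contains $\Pi_{1l}$.

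Approximate $a_e^{-1}$ by a polynomial in $a_e$ of fixed degree. Lemma 1 then makes $\|B_{kl}^*B_{k'l'}\|$ smaller than any prescribed constant when $l\ne l'$. Use Eq. (6) first with $k=2$, and then in the $l$-th term with $k=l$:
$$1=\sum_{l\ge3}\ \sum_{l'\ne1,l}\langle B_{2l}\psi,B_{ll'}\psi\rangle+O(\xi)+o(1).$$
The double sum is at most $1/2$ in modulus, so $\xi\ge c$. ∎

## V. DESCENT TO THE LEVEL SPACING

### A. The estimates to be propagated

From here on, matrices act on $\mathcal H$ and are also viewed as vectors in $\mathcal H\otimes\mathcal H$. At $z=E+i\eta$, put
$$n=D\eta,\qquad R=|G|^{1/2},\qquad v=\sqrt{\eta/D}\,R^2,\qquad\tilde Y=R^{-1}YR^{-1}.$$
Center the couplings by $\mathring A_a=A_a-c_a$, where $c_a=\tau(wA_a)/\tau w$. Then $\hat A_a=\sqrt\eta\,R\mathring A_aR$ is orthogonal to $v$. Define
$$\hat X=\sum g_a\hat A_a,\qquad\mathcal A\mathbf x=n^{-1/2}\sum x_a\hat A_a,\qquad\hat{\mathcal S}=\sum\hat A_a\otimes\hat A_a,$$
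so that $\hat{\mathcal S}(W)=\sum\hat A_aW\hat A_a$. Split the self-energy as $\hat{\mathcal S}(\tilde G)=\sigma\eta R^2+b$ with $b\perp v$.

Put $\epsilon=N^{-\delta_0/24}$ and $L=N^{\delta_1}$. We choose a large constant $q$, and then $\delta_1$ so small that every power of $L$ below is at most $\epsilon^{-1/100}$. Exponents denoted by $C$ do not depend on $q$ or $\delta_1$.

**Proposition 6.** *Let $H(\mu)=\sum h_i+\sqrt\mu X$ with $1-N^{-\delta_0/3}\le\mu\le1$. Uniformly for $E\in I$ and $N^{1/100}/D\le\eta\le N^{-3\delta_0/4}$:*

- (A) $\eta|\tau G^2|\prec\epsilon^{1/4}$;
- (B) $\|\mathcal A\|^2\prec\gamma:=N^{-1}+\epsilon^{-1}n^{-2}$;
- (C) $\Delta:=\hat{\mathcal S}-\kappa|v\rangle\langle v|\prec\epsilon$ *for some* $\kappa\asymp1$;
- (D) $\|b\|_F\prec\sqrt{\epsilon n}$;
- (E) $b\prec L^{-q}$.

Condition (C) says that the couplings mix all states near $E$. Conditions (D) and (E) say that the self-energy is nearly scalar there. For small $\delta_0$ we have $\gamma\le\epsilon^{10}$.

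The proof lowers $\eta$ by a factor $L$ at a time. The number of steps is bounded, so each step may use slightly larger ranges of $\mu$ and $E$ than it delivers.

*Starting range.* For $N^{-\delta_0}\le\eta\le N^{-\delta_0/2}$, Lemma 4 gives (A). For unit $\mathbf x$, Eq. (1) gives $\tau(\sum x_aA_a)^2\le CN^{-4}$. This proves (B) and makes the centering negligible.

As a map in Frobenius norm, $\mathcal S=\mathcal R^*\mathcal R+O(N^{-2})$, where
$$\mathcal RW=\binom m2\sum_\alpha\lambda_\alpha p^\alpha_{12}\,\mathrm{tr}_{12}(W)\,p^\alpha_{12}.$$
The range of $\mathcal R^*$ consists of matrices $\mathsf P\beta\mathsf P$ with $\beta$ trivial on leg 1. Subtracting a scalar from $\beta$ and using Eq. (3),
$$\sqrt\eta\,(R\otimes R)\mathcal R^*=|v\rangle\langle\ell|+O_\prec(\eta^{1/12})$$
for a bounded functional $\ell$. The identity has a bounded preimage under $\mathcal R^*$, so $\|\ell\|\asymp1$. This gives (C). It also gives (D), because $\|\mathcal RG\|_2\prec1$. Condition (E) in this range is proved in Section V D.

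*Consequences.* Suppose the estimates hold down to $\eta$. Integrating (A) gives
$$\tau w=\pi\rho(E)+o(1),\quad\|v\|_F\asymp1,\quad\|v\|\le n^{-1/2},\quad\mathrm{Tr}\,v\prec\sqrt n.\tag{7}$$
We also have
$$\sum\hat A_a^2\prec1,\qquad\mathrm{Tr}\sum\hat A_a^2\prec n.\tag{8}$$
Indeed, by (B), the centering vectors at heights $y$ and $2y$ differ by $O_\prec(\sqrt y)$. For every $y\ge\eta$, condition (E), or Lemma 5 when $y\ge N^{-\delta_0}$, therefore gives
$$\sum\mathring A_aw_y\mathring A_a\prec|H-E-iy|/y.$$
Equation (5) now gives the first bound. For the second, expand both factors $|G|$ and use $\tau(w_{y'}|H-E-iy|)\prec y$ for $y'\le y$.

Consequently $\hat X$, $b$ and $\sigma$ are $\prec1$, and $\|\hat X\|_F\prec\sqrt n$. Since $\mathrm{Im}\,\tilde G=\sqrt n\,v$, condition (C) gives $\mathrm{Im}\,\sigma=\kappa\,\tau w+O_\prec(\epsilon)$.

### B. One step

Let $y$ be the target height, and put $\eta=\Lambda y$ with $\Lambda=L^2$ or $L^{8q}$. Condition on $H_0=H(\mu-T)$. The quantities $R$, $v$, $\hat A_a$ and the tilde now refer to $H_0$ at $E+i\eta$.

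Choose $T=\eta N^{-o(1)}$ so that $\sqrt{T/\eta}\,\|\hat X\|$ and $T(1+|\sigma|)/\eta$ are $o(1/\log N)$. With independent Brownian motions $\mathsf b_a$ and their filtration $\mathcal F_t$, put
$$H_t=H_0+\sum\mathsf b_a(t)\mathring A_a,\qquad G_t(\zeta)=(H_t-\zeta)^{-1},\qquad g=\mathsf b(T)/\sqrt T.$$
A Neumann series gives $\tilde G_t(E+iy')=O(1)$ for $y'\ge\eta$. By Eq. (5) and the resolvent identity, for $|\zeta-E|\le C\eta$,
$$\widetilde{|G_t(\zeta)|}\prec\frac\eta{\mathrm{Im}\,\zeta},\qquad\|\tilde G_t(\zeta)-\tilde G\|_F\prec\frac{\eta\sqrt n}{\mathrm{Im}\,\zeta}.\tag{9}$$

Two changes of reference are harmless.

- At any of the points $(H_t,\zeta)$ used below, (B) shows that the centering vector differs from the initial one by $O_\prec(\Lambda^C\sqrt{\gamma\eta})$. This changes $\Delta$, $b$ and $\|b\|_F/\sqrt n$ by only $O_\prec(\Lambda^C\sqrt\gamma)$.
- A statement about $H_T$ at $E$ is a statement about $H(\mu)$ at $E+\sqrt T\sum c_a(E)g_a$. This shift is $o(1)$ and continuous in $E$, so the shifted energies cover any slightly smaller interval.

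Put $\varsigma(\omega)=\mathrm{Re}(\sigma-\kappa\tau G)+\kappa\tau G_0(\omega)$, and consider the paths $\zeta_t=\omega-t\varsigma(\omega)$. Let
$$\Omega_t=\{\zeta:\ |\mathrm{Re}\,\zeta-E|\le(2-t/T)\eta,\quad y/2+c(T-t)\le\mathrm{Im}\,\zeta\le\eta\}.$$
By (A), $T|\varsigma'|=o(1)$ at heights at least $cT$. Each $\zeta\in\Omega_t$ is therefore the endpoint of a path, with $\mathrm{Im}\,\omega\ge cT$ and $d\omega/d\zeta=1+o(1)$. At earlier times the path lies in the corresponding region or above height $\eta$. We abbreviate $G_t=G_t(\zeta_t)$.

Define
$$\mathsf w=1+\sum_{y'=2^iy\le\eta}\mathrm{Im}\,\tilde G_T(E+iy'),\qquad u_t=n^{-1/2}\,\mathrm{Im}\,\tilde G_t,$$
where $u_t$ follows the path ending at $E+iy$. Then $\widetilde{|G_T(E+iy)|}\prec\mathsf w\prec\Lambda$.

**Lemma 7.** *Put $b_t=\hat{\mathcal S}(\tilde G_t)-\varsigma(\omega)\eta R^2$.*

*(i) For $t'\le t$, the quantities $|\tau G_t-\tau G_0|$, $\|b_t\|_F/\sqrt n$ and $\|\mathbb E[\tilde G_t|\mathcal F_{t'}]-\tilde G_{t'}\|_F/\sqrt n$ are $\prec\Lambda^C\sqrt\epsilon$.*

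*(ii) If (E) holds down to $y/2$, then $\mathbb E[\mathsf w|\mathcal F_t]\prec\eta/(T-t)$. If (E) holds only down to $2Ly$, the bound holds with an extra factor $L$.*

*(iii) Suppose (E) holds down to $y/2$, $\Lambda=L^2$, $t\le T/2$ and $l\le4$. Up to $O_\prec(1)$, $\mathbb E[\mathsf w^{\otimes l}|\mathcal F_t]$ is a sum over partial pairings of the $l$ factors. Unpaired factors contribute $O_\prec(1)$. A pair contributes $\chi|u_t\rangle\langle u_t|+O_\prec(1)$, where $\chi\prec\Lambda$ depends only on $H_0$.*

*Proof.* (i) By Itô's formula, the drift of $\tilde G_t$ is $\eta^{-1}\tilde G_tb_t\tilde G_t$. Also,
$$b_t=b+\Delta(\tilde G_t-\tilde G)+\big[\kappa(\tau G_t-\tau G_0)+O_\prec(\epsilon)\big]\eta R^2.\tag{10}$$
By (B) and the Maurey–Pisier inequality, for fixed $W$,
$$n^{-1/2}\,\mathrm{Tr}\,W(\tilde G_t-\mathbb E\tilde G_t)\prec\Lambda^2\sqrt\gamma\,\|W\|_F.\tag{11}$$
Hence $\vartheta=\mathbb E\tau G_t-\tau G_0$ satisfies $|\dot\vartheta|\le C|\vartheta|/\mathrm{Im}\,\zeta_t+O_\prec(\Lambda^C\sqrt\epsilon/\eta)$ as long as $|\vartheta|\le1$. Gronwall's inequality gives the first claim. Equation (10) and the drift formula give the others.

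(ii) Apply (E) to $H_t$ at $\zeta_t$. By (i), its scalar part is $\varsigma(\omega)+O_\prec(\Lambda^C\sqrt\epsilon)$. The drift of $G_t$ is therefore $|G_t|^{1/2}O_\prec(L^{-q}/\mathrm{Im}\,\zeta_t)|G_t|^{1/2}$.

Let $\Psi$ be the supremum of $\|\mathbb E[\tilde G_{t'}(\zeta)|\mathcal F_t]\|$ over $t'\ge t$ and $\zeta\in\Omega_{t'}$. Integrating the drift and using Eq. (5) gives
$$\Psi\prec\eta/(T-t)+L^{-q}(1+\Psi),$$
and the last term is absorbed. For the second assertion, apply this at height $4Ly$ and use $w_{y'}\le4Lw_{4Ly}$ for $y\le y'\le4Ly$.

(iii) Take paths $\zeta^i_t$ ending at $E\pm iy_i$, and apply Itô's formula to $\bigotimes_i\tilde G^i_t$. The individual drifts are $O_\prec(\Lambda^CL^{-q}/\eta)$, which is negligible for large $q$. By (C), the covariation of factors $i,j$ is $(\kappa/\eta)\,p\,p^{\mathsf T}$ up to a negligible error, where
$$p=\tilde G_t^iv\tilde G_t^j=\sqrt{\frac\eta D}\;\frac{\tilde G_t^i-\tilde G_t^j}{\zeta_t^i-\zeta_t^j}.$$

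As in Eq. (11), the vector $p$ has covariance operator $\prec\Lambda^C\gamma$. Cauchy–Schwarz lets us replace it by its conditional mean, even in the presence of the other factors. By (i), the mean of the numerator is constant up to a negligible error; Cauchy's formula covers coincident points.

The resulting triangular system is solved by the sum over partial pairings. An unpaired factor contributes $\tilde G^i_t$, and a pair contributes
$$\frac{\kappa(T-t)}\eta\,\frac{\zeta_t^i-\zeta_t^j}{\zeta_T^i-\zeta_T^j}\;p\,p^{\mathsf T}.$$
For equal half-planes this is $O_\prec(1)$. For opposite half-planes, put $\rho_*=\langle u_0,v\rangle\asymp1$. Then
$$\zeta_t^i-\zeta_t^j=2i\kappa\rho_*(T-t)+O(y_i+y_j),$$
and $n^{-1/2}(\tilde G^i_t-\tilde G^j_t)=2iu_t+O_\prec((y_i+y_j)/\eta)$ in Frobenius norm. The pair therefore contributes
$$\frac{2\eta}{\rho_*(y_i+y_j)}\,|u_t\rangle\langle u_t|+O_\prec(1).$$
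Summing over the terms of $\mathsf w$ proves (iii). ∎

### C. From conditional means to single members

For a linear map $\Phi$ of $D\times D$ matrices, put $\Phi_{ij}=\Phi(|i\rangle\langle j|)$. Define its *size* by
$$|\Phi|^2=n^{-1}\max\Big\{\Big\|\sum\Phi_{ij}\Phi_{ij}^*\Big\|,\ \Big\|\sum\Phi_{ij}^*\Phi_{ij}\Big\|\Big\}.$$
Direct summation gives the following bounds, where $\mathrm{Tr}_1$ is the trace over the first tensor factor:

- $\hat{\mathcal S}$ has size $\prec\sqrt\gamma$, by (B) and Eq. (8).
- $Z\mapsto B^*(Z\otimes W)B$ has size at most $\|W\|\,\|B\|\,\|n^{-1}\mathrm{Tr}_1BB^*\|^{1/2}$.
- $Z\mapsto B^*Z$, with $Z$ viewed as a vector, has size at most $n^{-1/2}\|B\|_F$.

**Lemma 8.** *Let $F(g)$ be a sum of $N^{o(1)}$ terms, each constant, linear or bilinear in the matrices $\tilde G_T(\zeta)$, $\zeta\in\Omega_T$, or their imaginary parts. Suppose each term has size $\prec\Lambda^C\xi$ in either argument, when the other is frozen at its value or at a derivative in independent Gaussian directions. If $\mathbb E[F|\mathcal F_{T/2}]\prec a$, then*
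$$F\prec a+\epsilon^{-1/20}\xi,\qquad F(g_\theta)-F(g)\prec\theta a+\epsilon^{-1/20}\xi.$$
*The same holds conditionally on $\mathcal F_t$, with $T/2$ replaced by $(t+T)/2$.*

*Proof.* We first show that long products behave like matrices with independent entries. The mechanism is the one by which products of expanders give designs [17].

Let $Z=W_0\hat X_1W_1\cdots\hat X_kW_k$, with fixed contractions $W_i$ and independent copies $\hat X_i$. We claim that, for a large fixed $k$,
$$\Phi(Z)\prec\epsilon^{-1/100}|\Phi|.\tag{12}$$
Fix $p$ such that the $2p$-th root of every dimension involved is at most $\epsilon^{-1/100}$. Let $V=\sqrt\kappa\,v^{1/2}\mathsf Gv^{1/2}$, where $\mathsf G$ has independent standard real Gaussian entries. Then $\mathbb E\,V\otimes V=\kappa|v\rangle\langle v|$. By (C) and Wick's formula,
$$\mathbb E\hat X^{\otimes2p}-\mathbb EV^{\otimes2p}\prec\epsilon.$$

For $\mathsf S\subset\{1,\dots,k\}$, form $Z_{\mathsf S}$ by putting independent copies of $V$ in the positions $\mathsf S$. The moment $\mathbb E\,\mathrm{Tr}|\Phi(Z)|^{2p}$ is linear in each of the $k$ moment tensors. Therefore
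$$\sum_{\mathsf S}(-1)^{|\mathsf S|}\,\mathbb E\,\mathrm{Tr}|\Phi(Z_{\mathsf S})|^{2p}\prec\epsilon^kD^{Cp}|\Phi|^{2p}.$$
Choose $k$ so that $\epsilon^kD^{Cp}\le1$. For $\mathsf S\ne\emptyset$, the Khintchine inequality applied to one factor $V$ gives $\Phi(Z_{\mathsf S})\prec|\Phi|$. This bounds the $2p$-th moment for $\mathsf S=\emptyset$. Comparability of moments then proves Eq. (12).

Differentiate $F$ in $2k$ independent Gaussian directions. In every resulting term, one resolvent receives at least $k$ derivatives and becomes a product of the above form. The derivative is thus $\prec\epsilon^{-1/20}\xi$.

Let $P$ be the part of the Hermite expansion of $F$ of degree below $2k$. All derivatives of $F-P$ of order below $2k$ have mean zero. Iterating the Maurey–Pisier inequality gives $F-P\prec\epsilon^{-1/20}\xi$.

The function $\mathbb E_{g'}P(g_\theta)$ is a polynomial in $\cos\theta$ of bounded degree. For $0\le\cos\theta\le2^{-1/2}$ it is $\prec a+\epsilon^{-1/20}\xi$, by hypothesis and Jensen's inequality. Lagrange interpolation extends this bound to $\cos\theta=1$.

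Finally, $P(g_\theta)$ is a trigonometric polynomial in $\theta$ whose $L^p$ norms do not depend on $\theta$. Bernstein's inequality gives the second assertion. The conditional version is proved in the same way using the remaining Brownian increment. ∎

### D. Proof of Proposition 6

Primes denote quantities for $H_T$ at $E+iy$. Put $Q=\Lambda^{-1/4}R'R^{-1}$ and $\mathcal Q=Q\otimes Q$. Then $v'=\mathcal Qv$, and $\hat A'_a$ is the component of $\mathcal Q\hat A_a$ orthogonal to $v'$. Moreover,
$$Q^*Q\prec\Lambda^{-1/2}\mathsf w,\qquad\mathcal Q^*\mathcal Q\prec\Lambda^{-1}\mathsf w\otimes\mathsf w\prec\mathsf w\otimes1.\tag{13}$$
Assume (A)–(E) down to height $y_0$. We first prove (E) down to $y_0/2L$, and then (A)–(D) down to $y_0/L$.

**Condition (E).** Take $\Lambda=L^{8q}$, $\theta=\Lambda^{-1/4}$ and $t=T\cos^2\theta$. Put $t'=(t+T)/2$. Regard $b_T$ as a function of $g$, and let $b_*$ be its value at $\mathsf b(t)/\sqrt t$. Thus $b_*$ is $\mathcal F_t$-measurable.

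Up to recentering, $b'$ is the component of $\Lambda^{-1/2}Qb_TQ^*$ orthogonal to $v'$. Equations (7) and (13) give
$$b'\prec\|b_T-b_*\|+\Lambda^{-1/2}\|b_*^*\,\mathsf w\,b_*\|^{1/2}+\Lambda^C\sqrt\gamma.\tag{14}$$
Lemmas 7(ii) and 8 give $b_T\prec L$ and $b_T-b_*\prec L\theta$. By Lemma 7(i), the map $Z\mapsto b_*^*Zb_*$ has size $\prec\Lambda^C\sqrt\epsilon$. Also $\mathbb E[\mathsf w|\mathcal F_{t'}]\prec L\theta^{-2}$. The conditional form of Lemma 8 gives $b_*^*\mathsf wb_*\prec L^3\Lambda^{1/2}$. Hence $b'\prec L^2\Lambda^{-1/4}\le L^{-q}$.

**Condition (E) in the starting range.** Here Lemma 5 replaces Lemma 7(ii). Let $\Sigma_T=\sum\mathring A_aG_T(\zeta)\mathring A_a$, and let $\Sigma_*$ be its value at $\mathsf b(t)/\sqrt t$. Both are $\prec1$ and have imaginary part at least $c$. Thus $b_T\prec1$, and Lemma 8 gives $\eta R(\Sigma_T-\Sigma_*)R\prec\theta$.

Put $T'=T-t'$ and $M=(H_{t'}-\zeta-T'\Sigma_*)^{-1}$. Then $\|M\|\le C/T'$. Expanding twice about $G_{t'}(E+i\eta)$ gives $\tilde M\prec\eta/T'$. Integration by parts gives
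$$\mathbb E[G_T|\mathcal F_{t'}]=M+T'M\,\mathbb E[(\Sigma_T-\Sigma_*)G_T|\mathcal F_{t'}].$$
Hence $\mathbb E[\mathsf w|\mathcal F_{t'}]\prec\theta^{-2}+\theta\Lambda\prec\Lambda^{3/4}$. Lemma 8 and Eq. (14) now give $b'\prec\Lambda^{-1/8}=L^{-q}$. This covers $N^{-\delta_0}\le y\le N^{-3\delta_0/4}$ and starts the induction.

For the remaining conditions take $\Lambda=L^2$.

**Condition (A).** Lemma 7(i) gives $\tau G_T(\zeta)=\tau G_0(\omega(\zeta))+O_\prec(\Lambda^C\sqrt\epsilon)$ for $|\zeta-E-iy|\le y/2$. Differentiate by Cauchy's formula and use (A) at $\omega$.

**Condition (B).** Put $B(\mathbf x,x_0)=\mathcal A\mathbf x+x_0\sqrt\gamma\,v$. By Eq. (8),
$$\|B\|^2\prec\gamma,\qquad\|B\|_F\prec1,\qquad n^{-1}\mathrm{Tr}_1BB^*\prec n^{-2},$$
and the other partial trace is the same. Let $\phi=B^*u_T$ and
$$F=B^*(\mathsf w\otimes\mathsf w)B-\chi\,\phi\phi^*.$$
By Lemma 7 and Eq. (11), the conditional means of $\phi$ and $F$ at time $T/2$ are $\prec\sqrt\gamma$ and $\prec\gamma$. Apply Lemma 8 with $\xi=1/n$ and $\xi=\sqrt\gamma/n$, respectively. Since $1/n\le\sqrt{\epsilon\gamma}$, we obtain $\phi\prec\sqrt\gamma$ and $F\prec\gamma$.

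As $\langle u_T,v\rangle\asymp1$, each unit $\mathbf x$ admits $x_0\prec1$ with $(\mathbf x,x_0)\perp\phi$. Then
$$\|\mathcal A'\mathbf x\|_F^2\le\Lambda\|\mathcal QB(\mathbf x,x_0)\|_F^2\prec\gamma\le\gamma'.$$

**Conditions (C) and (D).** For $B$ depending only on $H_0$, Eq. (13) and Lemmas 7(ii) and 8 give
$$\|\mathcal QB\|^2\prec\|B\|^2+\epsilon^{-1/20}\|B\|\,\|n^{-1}\mathrm{Tr}_1BB^*\|^{1/2}.\tag{15}$$
Up to recentering, $\Delta'=\mathcal Q\Delta\mathcal Q^*$, with $\kappa$ unchanged. Since $\|\mathcal Q\|^2\prec\Lambda$, eigenvalues of $\Delta$ of modulus below $\epsilon/\Lambda$ contribute $O_\prec(\epsilon)$. Let $B^2$ be the remaining part of $|\Delta|$, so that $B^2\le\Lambda\Delta^2/\epsilon$. By (B) and Eq. (8), $n^{-1}\mathrm{Tr}_1\Delta^2\prec\gamma$. Equation (15) gives (C).

By Eqs. (9) and (10),
$$\|b'\|_F/\sqrt{n'}\prec\|\mathcal Qb\|_F/\sqrt n+\Lambda^C\epsilon.$$
Equation (15), applied to the single vector $B=b/\sqrt n$, gives (D). This completes the induction. ∎

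### E. Convergence of the covariance

Let $\mathsf W$ be the GOE of Section II on $\mathcal H$. Define $\mathring{\mathsf W}$ and $\hat{\mathsf W}$ as for $A_a$. Put
$$\Theta=\hat{\mathcal S}-\kappa_*\,\mathbb E\,\hat{\mathsf W}\otimes\hat{\mathsf W},$$
where $\kappa_*$ minimizes the norm $\nu_1=\|\Theta\|_F$ of this four-index tensor. Let $\nu_2=n^{-1/2}\,\mathrm{dist}_F(\Theta(\tilde G),\mathbb Cv)$.

**Lemma 9.** *For $N^{1/100}\le n\le\sqrt N$ and $i=1,2$, we have $\nu_i\prec\epsilon^{-i}(n/\sqrt N)^{1/2}$.*

*Proof.* Before centering, the GOE tensor has entries $v_{ik}v_{jl}+v_{il}v_{jk}$. With or without centering, its Frobenius norm is of order one. It maps any contraction to within $O(1)$ of $\mathbb Cv$ in Frobenius norm.

For $n\ge\sqrt N/L^2$, we have $\nu_1\le\|\hat{\mathcal S}\|_F\le n\|\mathcal A\|\|\mathcal A\|_F\prec\epsilon^{-1/2}$. Also $\nu_2\prec1$ by (D). This proves the claim in that range. We descend from there with $\Lambda=L^2$.

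Let $\mathcal Z$ project along $v$ onto $u_0^\perp$. Change $\kappa_*$ by $O_\prec(\nu_1)$ and apply $\mathcal Z\otimes\mathcal Z$, to obtain a tensor $\Theta_0$ orthogonal to $u_0\otimes u_0$ in all three pairings of its indices. This is possible because $\mathcal Z$ removes one pairing, while the other two coincide by symmetry and are of order one on the GOE tensor. We have $\|\Theta_0\|_F\prec\nu_1$.

The terms of order $\chi^2$ in Lemma 7(iii) vanish on $\Theta_0$. Hence
$$\mathbb E\,\langle\Theta_0,\mathsf w^{\otimes4}\Theta_0\rangle\prec\Lambda\nu_1^2.$$
The gradient of this form in $g$ is $\prec\Lambda^C\sqrt{n\gamma}\,\nu_1^2$, and $n\gamma\le\epsilon$ in the present range. So the bound holds without the expectation. Equation (13) gives $\nu_1'\prec\Lambda^{-1/2}\nu_1$.

The same argument with two factors gives $\|\mathcal Q\mathcal Z\Theta(\tilde G)\|_F\prec\Lambda^{-1/2}\sqrt n\,\nu_2$. Three changes remain:

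- Replacing $\tilde G$ by $\tilde G_T$ is controlled by Eq. (9).
- The minimizer $\kappa_*$ moves by $O_\prec(\nu_1)$.
- Recentering adds a tensor $v'\otimes W+W\otimes v'$ with $\|W\|_F\prec\Lambda^C\nu_1$.

Each contributes $O_\prec(\Lambda^C\nu_1)$ to $\nu_2'$. Thus $\nu_2'\prec\Lambda^{-1/2}\nu_2+\Lambda^C\nu_1$, and the lemma follows by induction. ∎

## VI. SPACINGS AND THEIR RATIOS

Take $n=N^{1/50}$, so that $\nu_1,\nu_2\le N^{-1/5}$. Condition on $H_0=H(1-T)$, with $T=\eta N^{-o(1)}$ sufficiently small, and fix $E\in I$.

Comparison with (C) gives $\kappa_*\asymp1$. Since $\mathrm{Im}\,\Theta(\tilde G)=\sqrt n\,\Theta(v)$, there is a real $\sigma_0\prec1$ with
$$\|\Theta(\tilde G)-\sigma_0\eta R^2\|_F\prec N^{-1/5}\sqrt n.$$
For $0\le\vartheta\le1$, put
$$H^\vartheta=H_0+\sqrt{T\vartheta}\sum g_a\mathring A_a+\sqrt{T\kappa_*(1-\vartheta)}\,\mathring{\mathsf W}+T\vartheta\sigma_0.$$
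Up to scalar shifts, $H^1$ is the embedded Hamiltonian and $H^0$ is $H_0+\sqrt{T\kappa_*}\,\mathsf W$. In the second case the shift is $o(\eta)$.

The perturbation is bounded, as a form, by $o(1)|H_0-z|$. The min–max principle gives
$$|E_i(H^\vartheta)-E_i(H_0)|\le o(1)\,|E_i(H_0)-z|.\tag{16}$$
Equation (9) also holds for $H^\vartheta$.

Take finitely many points $\zeta_i$ with $|\zeta_i-E|\le C\eta$ and $|\mathrm{Im}\,\zeta_i|\ge c/D$. Let $G_i=(H^\vartheta-\zeta_i)^{-1}$ and $p_i=\tilde G_iv\tilde G_i$, so that $\|p_i\|_F\prec n^2$. Let $f$ be a function of the $\tau G_i$ with two bounded derivatives. Gaussian integration by parts expresses $\frac d{d\vartheta}\mathbb Ef$ through terms bounded by
$$n^{-1/2}\|p_i\|_F\,\|\Theta(\tilde G_i)-\sigma_0\eta R^2\|_F\qquad\text{and}\qquad n^{-1}\|p_i\|_F\|p_j\|_F\,\nu_1.$$
Both are $\prec n^3N^{-1/5}$, which tends to zero.

Let $E'$ be uniform in $[E,E+\eta]$, and let $\Xi^\vartheta(E')$ be the configuration of points $D\rho(E)(E_i(H^\vartheta)-E')$. The quantities $\mathrm{Im}\,\tau G_i$, with $\zeta_i-E'$ of order $1/D$, are integrals of Poisson kernels against this configuration. They are tight, because their averages over $E'$ are bounded by Eqs. (7) and (16). Combinations of Poisson kernels approximate every continuous compactly supported function in the norm $\sup(1+x^2)|\cdot|$. Hence $\Xi^0(E')$ and $\Xi^1(E')$ have the same limit in law.

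By Eq. (7), the theorem quoted in Section II applies to $H_0$ with $\eta_*=N^{1/100}/D$, $\ell=N^{-1/100}$ and $t=T\kappa_*$. The free-convolution density is $\rho(E)+o(1)$. The common limit is therefore $\mathrm{Sine}_1$.

Now fix the couplings and average over $E'$ alone. This gives a random probability measure on configurations, whose mean tends to $\mathrm{Sine}_1$. Its limit points are translation invariant, since $D\eta\to\infty$. An ergodic law is not a nontrivial mixture of invariant laws. The random measure therefore converges to $\mathrm{Sine}_1$ in probability.

Apply this to the functionals $\sum_i\phi(x_i)f(x_{i+1}-x_i,\dots,x_{i+k}-x_{i+k-1})$, with $\phi,f\ge0$ continuous and compactly supported. By Fatou's lemma, every limit of the empirical spacing measure in $[E,E+\eta]$, normalized by $D\rho(E)\eta$, dominates the law of $(s_1,\dots,s_k)$. By Eqs. (7) and (16), its total mass tends to one. So it converges to that law.

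Finally, divide $I$ into intervals of length $\eta$, and assign level indices to them using $H_0$. By Eq. (16), each index set agrees with the one just treated, up to a fraction $o(1)$. Scalar shifts do not change spacings, and they move energies by $o(1)$. Summing over the intervals and using bounded convergence proves the assertion for levels in $I$.

Finite unions of such intervals exhaust the mass of $\rho$, which gives the limit stated in the theorem. The ratio $s_2/s_1$ is almost surely continuous under the limit law, so the statements about $r_i$ and $\tilde r_i$ follow. ∎

## VII. CONCLUSIONS

For every fixed particle number $m\ge3$, the ensembles EGOE(1+2), EGOE(1+2)-$\mathbf s$, BEGOE(1+2), BEGOE(1+2)-$F$ and BEGOE(1+2)-$S1$ have GOE spacing statistics in the limit of many orbitals. The numerical finding of Ref. [3] thus becomes a theorem in this limit. It holds at every fixed positive strength, for any number of consecutive spacings, and without an ensemble average. In particular, with a mean field there is no change of bulk statistics at $m=4$, where the condition $2k>m$ of Ref. [6] ceases to hold.

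The mean field is used in Lemmas 3 and 4, so the pure two-body ensembles are not covered. Nor does the theorem address finite filling, the dense boson limit, the lowest levels, or the mean of the unbounded variable $r$. The Poisson to GOE transition [18] also remains to be derived. At fixed $m$, the theorem shows that it can occur only at strengths that vanish as $N\to\infty$.
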